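\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\DeclareMathOperator{\re}{Re}

\title{Negatively curved Finsler metrics on projective hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=6pt
\maketitle

\begin{abstract}
We construct strongly convex Finsler metrics of negative holomorphic curvature on most hypersurfaces of degree $d$ in $\PP^N$, as soon as $d\geq C(N\log N)^2$. The metric is explicit: its weight is a weighted $L^2$-norm of the defining polynomial on the tangent line. In dimension two we go further, and find surfaces in $\PP^3$ of every large degree that carry a Hermitian metric of negative holomorphic sectional curvature.
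\end{abstract}

\section{Introduction}

Let $X$ be a compact complex manifold. If $X$ has a Hermitian or Finsler metric of negative holomorphic curvature, then $X$ is hyperbolic by the Ahlfors--Schwarz lemma, see \cite{GR65,Kob70}. Kobayashi \cite{Kob70} asked about the converse, and he conjectured that a general hypersurface of high degree in $\PP^N$ is hyperbolic. The converse is false: Demailly \cite[Section 8]{Dem97} found hyperbolic surfaces with no such metric, Hermitian or Finsler. The hyperbolicity of general hypersurfaces of high degree is a theorem \cite{Siu15,Bro17} (see \cite{HHMX26,XZ26} for recent work on the degree).

This leaves the question whether hypersurfaces carry negatively curved metrics. For a complete intersection $X\subset\PP^N$ of dimension $n$ and codimension $c$, such metrics are known when $c$ is large. Mohsen \cite{Moh22} obtained examples with $c\geq 2n$ on which the induced K\"ahler metric has negative holomorphic sectional curvature. If $c\geq n$, a general $X$ of high multidegree has ample cotangent bundle \cite{BD18,Xie18}, and hence a negatively curved Finsler metric \cite{Kob75}. If $c<n$, there are no symmetric differentials \cite{Sak79}, and this approach stops. On a hypersurface there are not even invariant jet differentials of order less than $n$ \cite{Div08}, and the metrics built from jet differentials in \cite{Bro17,Den20} depend on derivatives of order at least $n$. To our knowledge, no smooth hypersurface of dimension at least two in projective space was known to have a Hermitian or Finsler metric of negative holomorphic curvature.

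We answer the question for Finsler metrics in every dimension, and for Hermitian metrics in dimension two. Before stating the results, we fix a measure. A \emph{random polynomial} of degree $d$ on $\C^{N+1}$ is
\begin{equation}\label{random}
f(y)=\sum_{|m|=d}a_m\sqrt{d!/m!}\;y^m,
\end{equation}
where the $a_m$ are independent standard complex Gaussians. Its law is unitarily invariant. We write $|v|$ for the Fubini--Study norm.

\begin{theorem}\label{thm finsler}
Let $N\geq3$ and $K=\lceil 60(N+1)\log d\rceil$, and assume $d\geq 2400K^2$, $d\geq2$. With probability at least $1-d^{-N}$, the hypersurface $X=\{f=0\}\subset\PP^N$ is smooth and has a strongly convex Finsler metric $F$ with $|v|^2\leq F(v)^2\leq2|v|^2$, whose holomorphic curvature is at most $-d/(1000K^2)$.
\end{theorem}

The assumption holds for $d\geq C(N\log N)^2$, with $C$ an absolute constant. For fixed $N$ the curvature bound is optimal up to the factor $\log^2d$. Indeed, the Gauss--Bonnet formula on a smooth plane section shows that no Finsler metric with $F(v)\geq|v|$ has curvature everywhere below $-2(d-3)$.

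Our use of a fiberwise $L^2$-norm follows Wu \cite{Wu21}. He produces convex Finsler metrics with a curvature sign from $L^2$-metrics on the direct image of $O(k)$ along projective fibers, and takes $k$ large to absorb the curvature of the auxiliary data. Our fibers are the lines of $\PP^N$. A tangent vector determines a pointed line $(x,\ell)$, and we multiply the Fubini--Study metric by $e^{\varepsilon\psi}$, where $\psi(x,\ell)$ is a weighted $L^2$-norm of $f|_\ell\in H^0(\ell,O(d))$. A curve that bends in $\PP^N$ is negatively curved because it bends. A curve that does not bend is governed by the Laplacian of $\psi$ along $\ell$, which the weights make positive wherever $f$ vanishes. For $d$ large this absorbs the positive curvature of $\PP^N$. Convexity follows here from an estimate of the Hessian, which takes the place of the Minkowski inequality in \cite{Wu21}. The observation that rescaled hypersurfaces of high degree can be kept away from lines is Mohsen's; he used it to prove hyperbolicity \cite{Moh22}.

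\begin{corollary}\label{cor}
Let $L$ be a very ample line bundle on a projective manifold $M$ of dimension at least two. For every large $d$, the linear system $|L^d|$ contains smooth hypersurfaces that have a strongly convex Finsler metric of negative holomorphic curvature.
\end{corollary}

On a surface in a flat three-dimensional space, a curve can fail to bend only in an asymptotic direction, and there are usually just two of these. This is what allows us to replace the Finsler correction by a Hermitian one.

\begin{theorem}\label{thm hermitian}
For every large $d$, there is a nonempty open set, in the Euclidean topology, of smooth surfaces of degree $d$ in $\PP^3$ that have a Hermitian metric of negative holomorphic sectional curvature. Every smooth surface without entire curves in a three-dimensional complex torus also has such a metric.
\end{theorem}

We do not know whether Theorem \ref{thm finsler} holds on a Zariski open set of hypersurfaces, whether the metrics in Theorem \ref{thm hermitian} can be K\"ahler, or whether Hermitian metrics exist on hypersurfaces of higher dimension.

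Section \ref{sec review} sets up the notation and defines the metric. Theorem \ref{thm finsler} and Corollary \ref{cor} are proved in Section \ref{sec proof}, apart from the convexity, which is checked in Section \ref{sec convex}. Theorem \ref{thm hermitian} is proved in the last section.

\section{Holomorphic curvature of Finsler metrics}\label{sec review}

\subsection{Finsler metrics}
A Finsler metric on $X$ is a function $F$ on $T_X$, smooth and positive away from the zero section, with $F(\lambda v)=|\lambda|F(v)$ for $\lambda\in\C$. We put $G=F^2$. The metric is \emph{strongly convex} if the real Hessian of $G$ on each tangent space is positive definite away from $0$.

Write $\Delta=\partial^2/\partial t\,\partial\bar t$. An immersed holomorphic germ $\gamma:(\C,0)\to X$ inherits the metric $G(\gamma')|dt|^2$, whose Gaussian curvature is
\begin{equation}\label{gauss}
-\frac{2}{G(\gamma')}\,\Delta\log G(\gamma').
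\end{equation}
The \emph{holomorphic curvature} of $F$ at $v$ is the supremum of (\ref{gauss}) at $t=0$ over all germs with $\gamma'(0)=v$. For a Hermitian metric $h$ with Chern connection $\nabla$ and curvature $R$, we have
\begin{equation}\label{herm}
\Delta\, h(\gamma',\gamma')=-R(\gamma',\bar\gamma',\gamma',\bar\gamma')+|\nabla_{\gamma'}\gamma'|^2_h,
\end{equation}
and the last term can be made zero at $t=0$ by the choice of $\gamma''(0)$. So $h$ has negative holomorphic sectional curvature at a point if $\Delta h(\gamma',\gamma')>0$ for all immersed germs there.

\subsection{Polynomials restricted to lines}
Let $f$ be a homogeneous polynomial of degree $d$ on $\C^{N+1}$. For an orthonormal triple $(x,v,a)$ in $\C^{N+1}$, write
\begin{equation}\label{expand}
f(y_0x+y_1v+y_2a)=\sum_{j,k}c_{j,k}\,e_{j,k},\qquad e_{j,k}=\Big(\frac{d!}{(d-j-k)!\,j!\,k!}\Big)^{1/2}y_0^{d-j-k}y_1^jy_2^k.
\end{equation}
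Coefficients with an index out of range are zero. The $e_{j,k}$ are orthonormal for $\binom{d+2}{2}$ times the $L^2$-product of the invariant probability measure on the unit sphere of $\C^3$. We abbreviate $c_j=c_{j,0}$ and $b_j=c_{j,1}$.

The numbers $|c_j|$ depend only on the point $[x]$ and the line $\ell$ through $[x]$ and $[v]$. Thus they are functions on the flag manifold $P(T_{\PP^N})$, and $\sum_j|c_j|^2$ is a multiple of the squared $L^2$-norm of $f|_\ell$. Fix an integer $2\leq K\leq d/2$. Put $\mu_j=(j+1)(d-j)$ and
\begin{equation}\label{weights}
w_j=\sum_{i=j}^{K-1}\frac{d(K-i)}{\mu_i},\qquad \psi=\sum_jw_j|c_j|^2.
\end{equation}
In particular $w_j=0$ for $j\geq K$. Since $d(K-i)/\mu_i\leq2K/(i+1)$, we have $w_j\leq2K\log(K/j)$ for $1\leq j\leq K$, and so
\begin{equation}\label{wbound}
jw_j\leq K^2,\qquad 0\leq w_j\leq w_0\leq2K(1+\log K)\leq 2K^2.
\end{equation}
The Finsler metric we use is defined on all of $\PP^N$ by
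\begin{equation}\label{metric}
G(v)=|v|^2e^{\varepsilon\psi([v])}.
\end{equation}

\section{Proofs of Theorem \ref{thm finsler} and Corollary \ref{cor}}\label{sec proof}

We begin with a criterion that involves no probability.

\begin{proposition}\label{prop criterion}
Suppose that for every orthonormal triple
\begin{equation}\label{hyp}
S:=\sum_{j=1}^K|c_j|^2\geq m\qquad\text{and}\qquad\sum_{j\leq K,\ k\leq2}|c_{j,k}|^2\leq M,
\end{equation}
and let $\varepsilon=1/(8K^2M)$. Then $G$ is strongly convex and $|v|^2\leq G(v)\leq e^{1/4}|v|^2$. Moreover, for every germ $\gamma$ in $\PP^N$ with $\gamma(0)\in\{f=0\}$ and $|\gamma'(0)|=1$,
\[
\Delta\log G(\gamma')\big|_{t=0}\geq\tfrac12\varepsilon dm-2.
\]
\end{proposition}

\begin{proof}
By (\ref{wbound}), $0\leq\varepsilon\psi\leq1/4$. Strong convexity is Lemma \ref{lem convex} below.

After a change of parameter tangent to the identity, $\gamma$ has a holomorphic lift $z(t)$ to $\C^{N+1}$ with
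\[
z(0)=x,\qquad z'(0)=v,\qquad z''(0)=\alpha a,
\]
where $(x,v,a)$ is orthonormal and $\alpha\geq0$. From $|\gamma'|^2=|z\wedge z'|^2/|z|^4$ we get
\begin{equation}\label{FS}
\Delta\log|\gamma'|^2\big|_{t=0}=\alpha^2-2.
\end{equation}

Next we compute $\Delta\psi([\gamma'])$. It is the Levi form of $\psi$ on the tangent vector of the holomorphic curve $[\gamma']$ in the flag manifold, so we may use any holomorphic curve with that tangent vector. Define $E$ by $Ex=v$, $Ev=\alpha a$, and $E=0$ on $\{x,v\}^\perp$. The curve $\exp(tE)\cdot([x],\ell)$ has the required tangent vector. Both $E^*$ and $[E,E^*]$ preserve the flag $([x],\ell)$, and
\[
\exp(tE-\bar tE^*)\exp(\bar tE^*)=\exp(tE)\exp\big(\tfrac12|t|^2[E,E^*]\big)+O(|t|^3).
\]
Hence we may replace $\exp(tE)$ by the unitary matrix $\exp(tE-\bar tE^*)$.

This matrix changes the polynomial $P$ in (\ref{expand}) into $\exp(tA-\bar tA^*)P$, where
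\[
A=y_0\partial_1+\alpha y_1\partial_2,\qquad A^*=y_1\partial_0+\alpha y_2\partial_1.
\]
Therefore, with subscripts denoting coefficients in the basis $e_{j,k}$,
\begin{equation}\label{second}
\Delta\psi=\sum_jw_j\Big(|(AP)_{j,0}|^2+|(A^*P)_{j,0}|^2-\re\big[(AA^*P+A^*AP)_{j,0}\,\bar c_j\big]\Big).
\end{equation}
The two operators act by
\begin{align*}
(AP)_{j,k}&=\sqrt{(j+1)(d-j-k)}\,c_{j+1,k}+\alpha\sqrt{j(k+1)}\,c_{j-1,k+1},\\
(A^*P)_{j,k}&=\sqrt{j(d-j-k+1)}\,c_{j-1,k}+\alpha\sqrt{(j+1)k}\,c_{j+1,k-1}.
\end{align*}
In particular, with $\mu_{-1}=0$,
\begin{gather*}
(AP)_{j,0}=\sqrt{\mu_j}\,c_{j+1}+\alpha\sqrt j\,b_{j-1},\qquad (A^*P)_{j,0}=\sqrt{\mu_{j-1}}\,c_{j-1},\\
(AA^*P+A^*AP)_{j,0}=(\mu_j+\mu_{j-1}+\alpha^2j)\,c_j+2\alpha\sqrt{(j-1)\mu_{j-1}}\,b_{j-2}.
\end{gather*}
Substituting in (\ref{second}) and summing by parts, we obtain $\Delta\psi=Q_0+2\alpha Q_1+\alpha^2Q_2$, where
\begin{align*}
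Q_0&=\sum_j\mu_j(w_j-w_{j+1})\big(|c_{j+1}|^2-|c_j|^2\big),\\
Q_1&=\sum_j(w_j-w_{j+1})\sqrt{j\mu_j}\,\re(c_{j+1}\bar b_{j-1}),\\
Q_2&=\sum_jjw_j\big(|b_{j-1}|^2-|c_j|^2\big).
\end{align*}

By (\ref{weights}), $\mu_j(w_j-w_{j+1})=d(K-j)$ for $j\leq K$. So $Q_0=dS-dK|c_0|^2$, and this equals $dS$ because $c_0=f(x)=0$. For $j\leq K$ the coefficient in $Q_1$ is
\[
d(K-j)\sqrt{j/\mu_j}\leq dK/\sqrt{d-j}\leq K\sqrt{2d},
\]
so $|Q_1|\leq K\sqrt{2dSM}$. Finally, $Q_2\geq-K^2M$ by (\ref{wbound}). Combining these with (\ref{FS}) and minimizing in $\alpha$,
\begin{align*}
\Delta\log G(\gamma')&\geq\tfrac78\alpha^2-2\varepsilon\alpha K\sqrt{2dSM}+\varepsilon dS-2\\
&\geq\varepsilon dS-\tfrac{16}7\varepsilon^2K^2dSM-2=\tfrac57\varepsilon dS-2.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm finsler}]
The hypersurface is almost surely smooth. By Lemma \ref{lem random} below, (\ref{hyp}) holds with $m=K/5$ and $M=7K$ with probability at least $1-d^{-N}$. In that case $\varepsilon=1/(56K^3)$, and Proposition \ref{prop criterion} gives
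\[
\Delta\log G(\gamma')\geq\frac{d}{560K^2}-2\geq\frac{d}{1050K^2}
\]
for germs in $X$ with $|\gamma'(0)|=1$. Since $G(\gamma'(0))\leq e^{1/4}$, the curvature (\ref{gauss}) is at most $-d/(1000K^2)$.
\end{proof}

\begin{lemma}\label{lem random}
Under the assumptions of Theorem \ref{thm finsler}, (\ref{hyp}) holds with $m=K/5$ and $M=7K$ with probability at least $1-d^{-N}$.
\end{lemma}

\begin{proof}
We use the standard fact that a subset of the unit ball of a real normed space of dimension $p$ contains a $\rho$-net with at most $(1+2/\rho)^p$ points.

Let $\|f\|_\infty$ be the maximum of $|f|$ on the unit sphere. The Cauchy estimate on discs of radius $1/d$ gives $|df|\leq3d\|f\|_\infty$ on the unit ball. So $\|f\|_\infty$ is at most twice the maximum of $|f|$ on a $1/(6d)$-net of the sphere. At each point of the sphere $f$ is a standard Gaussian, hence
\[
\operatorname{Prob}(\|f\|_\infty>d)\leq(13d)^{2N+2}e^{-d^2/4}\leq d^{-6(N+1)}.
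\]

An orthonormal triple is an isometry $g:\C^3\to\C^{N+1}$. For the operator norm, the isometries have a $d^{-4}$-net with at most $d^{30(N+1)}$ points. For fixed $g$ the $c_{j,k}$ are independent standard Gaussians. If $\Gamma_p$ is a sum of $p$ of the variables $|c_{j,k}|^2$, the Chernoff bounds are
\[
\operatorname{Prob}(\Gamma_p\leq p/4)\leq(e^{3/4}/4)^p,\qquad\operatorname{Prob}(\Gamma_p\geq2p)\leq(2/e)^p.
\]
Apply the first with $p=K$ and the second with $p=3K+3$. Each is at most $e^{-0.6K}\leq d^{-36(N+1)}$. So outside an event of probability $3d^{-6(N+1)}\leq d^{-N}$, we have $\|f\|_\infty\leq d$, and at every point of the net the two sums in (\ref{hyp}) are at least $K/4$ and at most $6K+6$ respectively.

If $\|g-g'\|\leq d^{-4}$, then $|f\circ g-f\circ g'|\leq3d^{-2}$ on the unit sphere of $\C^3$. The two coefficient vectors therefore differ in $\ell^2$-norm by at most $3d^{-2}\binom{d+2}{2}^{1/2}\leq1$. As $K\geq1800$, we have $(\sqrt K/2-1)^2\geq K/5$ and $(\sqrt{6K+6}+1)^2\leq7K$. The lemma follows.
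\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Embed $M$ in some $\PP^N$, $N\geq3$, with $O(1)|_M=L$. By Bertini's theorem $M\cap\{f=0\}$ is almost surely a smooth hypersurface of $M$. Strong convexity and upper bounds for (\ref{gauss}) pass to submanifolds, so Theorem \ref{thm finsler} applies.
\end{proof}

\section{Convexity of the metric}\label{sec convex}

\begin{lemma}\label{lem convex}
If the second inequality in (\ref{hyp}) holds and $\varepsilon=1/(8K^2M)$, then the metric (\ref{metric}) is strongly convex.
\end{lemma}

\begin{proof}
Fix an orthonormal triple $(x,v,a)$ and identify the tangent space at $[x]$ with $x^\perp$. Rotating $v$ to $v\cos\theta+a\sin\theta$ changes $P$ into $\exp(\theta B)P$, where $B=y_1\partial_2-y_2\partial_1$. We have
\[
(BP)_{j,0}=\sqrt j\,b_{j-1},\qquad(B^2P)_{j,0}=\sqrt{2j(j-1)}\,c_{j-2,2}-jc_j.
\]
So the derivatives of $\psi$ at $\theta=0$ are
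\begin{align*}
\psi'&=2\re\sum_jw_j\sqrt j\,b_{j-1}\bar c_j,\\
\psi''&=2\sum_jjw_j\big(|b_{j-1}|^2-|c_j|^2\big)+2\re\sum_jw_j\sqrt{2j(j-1)}\,c_{j-2,2}\bar c_j.
\end{align*}
By (\ref{wbound}), $|\psi'|\leq K^2M$ and $|\psi''|\leq4K^2M$. The same bounds hold when $a$ is multiplied by a unimodular number. Thus, at $\zeta=0$, the function $\varphi(\zeta)=\varepsilon\psi([v+\zeta a])$ has gradient of norm at most $1/8$ and real Hessian of norm at most $1/2$.

Every unit vector in $x^\perp$ has the form $u=\lambda v+\sigma a$ for some $a$, with $\sigma\geq0$ and $|\lambda|^2+\sigma^2=1$. For small real $s$,
\[
G(v+su)=|v+su|^2e^{p(s)},\qquad p(s)=\varphi\Big(\frac{s\sigma}{1+s\lambda}\Big).
\]
Here $|p'(0)|\leq\sigma/8$ and $|p''(0)|\leq\sigma^2/2+\sigma|\lambda|/4\leq5/8$. Therefore
\[
e^{-p(0)}\frac{d^2}{ds^2}G(v+su)\Big|_{s=0}=2+4p'(0)\re\lambda+p''(0)+p'(0)^2\geq2-\tfrac14-\tfrac58>0.\qedhere
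\]
\end{proof}

\section{Hermitian metrics on surfaces}\label{sec herm}

We first find a Hermitian correction of the flat metric on surfaces in $\C^3$ that contain no line. We then transplant it to surfaces in $\PP^3$ which look like these at the scale $d^{-1/2}$.

\subsection{Surface germs without lines}
Let $J_k$ be the complex manifold of $k$-jets at $0$ of smooth surfaces through $0\in\C^3$. A set of surface germs is called compact if it is compact for the convergence of all jets. A smooth map $H$ from $J_k$ to the real vector space of Hermitian forms on $\C^3$ defines a tensor $h^S$ on each smooth surface $S\subset\C^3$, by
\[
h^S_p=H\big(j^k(S-p)\big)\big|_{T_pS}.
\]

\begin{proposition}\label{prop germs}
Let $\mathcal S$ be a compact $U(3)$-invariant set of germs of smooth analytic surfaces at $0\in\C^3$, none of which contains a line through $0$. Then there are $k$, a $U(3)$-equivariant $H$ on $J_k$, and $c>0$ such that for every $S\in\mathcal S$, the form $|\cdot|^2+h^S$ is positive at $0$ and has holomorphic sectional curvature at most $-c$ there.
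\end{proposition}

Let $\mathcal Z$ be the compact space of pairs $(S,v)$, where $S\in\mathcal S$ and $v\in T_0S$ is a unit asymptotic vector. This means that $S$ contains a germ $\gamma$ with $\gamma(0)=0$, $\gamma'(0)=v$ and $\gamma''(0)=0$. Put
\[
\Phi_H(S,v)=\Delta\,h^S(\gamma',\gamma')\big|_{t=0}.
\]
This is a continuous function on $\mathcal Z$, linear in $H$. If $\varphi$ is a function of jets, we write $D\varphi$, $D^2\varphi$ and $\Delta\varphi$ for the derivatives $\partial_t$, $\partial_t^2$ and $\partial_t\partial_{\bar t}$ at $t=0$ of $\varphi(j^k(S-\gamma(t)))$.

On the open set of jets where $S$ is a graph $z_3=u(z_1,z_2)$, let $\mathcal R$ be the countable ring of polynomials with rational coefficients in the derivatives of $u$ of positive order. It is closed under $\partial/\partial z_1$ and $\partial/\partial z_2$. Let $u''$ and $u'''$ be the quadratic and cubic forms of second and third derivatives, and let $\delta=\det u''\in\mathcal R$.

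\begin{proof}[Proof of Proposition \ref{prop germs}]
It is enough to find $H$ with $\Phi_H>0$ on $\mathcal Z$. Indeed, we can then average $H$ over $U(3)$. For a germ $\gamma$ in $S$ with $|\gamma'(0)|=1$, we have $\Delta|\gamma'|^2=|\gamma''|^2$ and $\Delta h^S(\gamma',\gamma')\geq-C(1+|\gamma''|^2)$ at $t=0$. By compactness, $\Delta h^S(\gamma',\gamma')>0$ when $|\gamma''(0)|\leq r$, for some $r>0$. Hence $\Delta\big(|\gamma'|^2+\varepsilon h^S(\gamma',\gamma')\big)>0$ for all such germs when $\varepsilon$ is small. By (\ref{herm}) and compactness, $\varepsilon H$ has the required properties.

Suppose no such $H$ exists. As in the duality arguments of Sullivan \cite{Sul76}, the Hahn--Banach theorem gives a probability measure $\mu$ on $\mathcal Z$ with
\begin{equation}\label{dual}
\int\Phi_H\,d\mu=0\qquad\text{for all $k$ and all $H$.}
\end{equation}
After averaging, $\mu$ is $U(3)$-invariant, so almost every $S$ is a graph. By Lemma \ref{lem measure} below, there is a pair $(S,v)$, with $S$ a graph, such that
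\begin{itemize}
\item[(i)] every $P\in\mathcal R$ with $P(0)=0$ satisfies $DP=D^2P=0$;
\item[(ii)] $\delta(0)=0$ or $u'''(v,v,v)=0$.
\end{itemize}
We will find a line in $S$ through $0$.

Let $\rho\in\mathcal R$ be the resultant of the binary forms $u''$ and $u'''$. Since $u''(v,v)=0$, (ii) shows that $\delta\rho$ vanishes at $0$.

Assume first that $\delta\rho\equiv0$ on $S$. This is the classical case of a ruled surface. If $\delta\equiv0$, the Gauss map has rank at most one, and its general fibers are linear. If $\delta\not\equiv0$, then near a general point one family of asymptotic curves satisfies $u'''(\gamma',\gamma',\gamma')=0$. Differentiating $u''(\gamma',\gamma')=0$ gives $u''(\gamma',\gamma'')=0$, so these curves are straight. In both cases $S$ contains lines arbitrarily close to $0$, and a limit of them passes through $0$.

Assume now that $\delta\rho\not\equiv0$. Then some partial derivative $P\in\mathcal R$ of $\delta\rho$ has $P(0)=0$ and $dP(0)\neq0$. By (i), $P\circ\gamma=O(t^3)$. So the smooth curve $\Sigma=\{P=0\}\subset S$ is tangent to $v$ and has an inflection at $0$. Let
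\[
\tau=P_{z_2}\,\partial/\partial z_1-P_{z_1}\,\partial/\partial z_2,\qquad\mathbf z=(z_1,z_2,u).
\]
The derivation $\tau$ preserves $\mathcal R$, is tangent to $\Sigma$, and is a nonzero multiple of $v$ at $0$. Each component $I$ of $\tau\mathbf z\wedge\tau^2\mathbf z$ lies in $\mathcal R$ and vanishes at $0$. By (i) and induction, $\tau^jI(0)=0$ for all $j$. Hence $\tau\mathbf z\wedge\tau^2\mathbf z\equiv0$ on $\Sigma$, and $\Sigma$ is a line. Either case contradicts the assumption on $\mathcal S$.
\end{proof}

\begin{lemma}\label{lem measure}
If a $U(3)$-invariant probability measure $\mu$ on $\mathcal Z$ satisfies (\ref{dual}), then (i) and (ii) hold $\mu$-almost everywhere.
\end{lemma}

\begin{proof}
Taking $H=\varphi|\cdot|^2$ in (\ref{dual}) gives $\int\Delta\varphi\,d\mu=0$ for every smooth function $\varphi$ of jets.

Let $\nu=[\nu_1:\nu_2:\nu_3]$ be the tangent plane, a holomorphic map from $J_k$ to the dual projective plane. The graphs are the jets with $\nu_3\neq0$. Fix $P\in\mathcal R$. By implicit differentiation, for $m$ large $\sigma=\nu_3^mP$ extends to a holomorphic section of $\nu^*O(m)$ that vanishes where $\nu_3=0$. Scale the Fubini--Study metric of this bundle so that $\|\sigma\|^2\leq1/10$ on $\mathcal S$. For $0<\eta<1/10$, the function $s_\eta=\log(\|\sigma\|^2+\eta)$ is less than $-1$ on $\mathcal S$, and on $\mathcal Z$
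\[
\Delta s_\eta\geq\frac{\eta\|\nabla_v\sigma\|^2}{(\|\sigma\|^2+\eta)^2}-C,\qquad\Delta\big(-\log(-s_\eta)\big)\geq\frac{|Ds_\eta|^2}{s_\eta^2}-C,
\]
with $C$ independent of $\eta$. Integrate both inequalities and let $\eta\to0$. The first shows that
\begin{equation}\label{first}
DP=0\quad\text{almost everywhere on }\{P=0\}.
\end{equation}
The second shows, by Fatou's lemma, that $|Ds|^2/s^2$ is integrable on $\{\sigma\neq0\}$, where $s=\log\|\sigma\|^2$. Note also that $\Delta s$ is bounded there.

Take a smooth $\chi:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$, and put $\chi_\Lambda=\chi(s/\Lambda)$. The quantity $|D\chi_\Lambda|^2+|\Delta\chi_\Lambda|$ is at most $C(|Ds|^2/s^2+1/\Lambda)$, and it vanishes unless $-2\Lambda\leq s\leq-\Lambda$. Hence
\begin{equation}\label{cutoff}
\int\big(|D\chi_\Lambda|^2+|\Delta\chi_\Lambda|\big)\,d\mu\to0\qquad(\Lambda\to\infty).
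\end{equation}

Now let $\beta$ be a vector-valued linear form on the tangent plane that depends holomorphically on the jet, and may be defined only up to sign. Let $0\leq\zeta\leq1$ be a smooth function of jets supported where $\beta$ is defined. The function $g(t)=\beta(\gamma'(t))$ is holomorphic, so by the Cauchy--Schwarz inequality
\[
\Delta(\zeta^2|g|^2)\geq\tfrac12\zeta^2|g'|^2-10|g|^2\big(|D\zeta|^2+|\Delta\zeta|\big).
\]
Extend $\zeta^2|\beta|^2$ to $\C^3$ by orthogonal projection and use it as $H$ in (\ref{dual}). This gives
\begin{equation}\label{cacc}
\int\zeta^2|g'(0)|^2\,d\mu\leq20\int|g(0)|^2\big(|D\zeta|^2+|\Delta\zeta|\big)\,d\mu.
\end{equation}

To prove (i), take $\beta=dP$ and $\zeta=\theta(\nu)(1-\chi_\Lambda)$, where $0\leq\theta\leq1$ has compact support in $\{\nu_3\neq0\}$. Then $g(0)=DP$ is bounded on the support of $\theta$, and $g'(0)=D^2P$. The right side of (\ref{cacc}) is at most
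\[
C\int\big(|D\chi_\Lambda|^2+|\Delta\chi_\Lambda|\big)\,d\mu+C\int_{\{s\leq-\Lambda\}\cap\operatorname{supp}\theta}|DP|^2\,d\mu,
\]
which tends to $0$ by (\ref{cutoff}) and (\ref{first}). So $D^2P=0$ almost everywhere on $\{P=0\}$. Since $\mathcal R$ is countable, (i) follows.

To prove (ii), take $P=\delta$ and $\zeta=\chi_\Lambda$. Where $\delta\neq0$ there are two asymptotic directions. Let $\beta=\iota$ be the involution of the tangent plane that has them as eigenlines, regarded as a map into $\C^3$. Although $\iota$ is unbounded near $\{\delta=0\}$, we have $\iota v=\pm v$, so $|g(0)|=1$. By (\ref{cacc}) and (\ref{cutoff}), $g'(0)=0$ almost everywhere on $\{\delta\neq0\}$.

At such a point choose the sign so that $\iota v=v$, and put $\gamma_\pm=(\gamma'\pm\iota\gamma')/2$. Both vectors are asymptotic, and $\gamma_-=O(t^2)$ because $\gamma''(0)=g'(0)=0$. Hence $u''(\gamma',\gamma')=2u''(\gamma_+,\gamma_-)=O(t^2)$. The derivative of the left side at $t=0$ is $u'''(v,v,v)$, which therefore vanishes.
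\end{proof}

\subsection{Surfaces of high degree}
For $g\in U(4)$ define a chart $\kappa_g:\C^3\to\PP^3$ by $\kappa_g(z)=[g(1,z/\sqrt d)]$. As $d\to\infty$, the pull-back of $d$ times the Fubini--Study metric converges to the Euclidean metric.

Choose unitary matrices $R(\xi)$, depending smoothly on small $\xi\in\C^3$, with $R(0)=1$ and with first column proportional to $(1,\xi)$. The chart with matrix $gR(z_0/\sqrt d)$ is centered at $\kappa_g(z_0)$, and
\begin{equation}\label{charts}
\kappa_g^{-1}\circ\kappa_{gR(z_0/\sqrt d)}(z)\to z+z_0\qquad(d\to\infty),
\end{equation}
locally uniformly with all derivatives in $(z,z_0)$.

The next lemma is a case of the avoidance theorem in \cite{Moh22}, which rests on the method of Donaldson \cite{Don96}. We give a short proof using the Lov\'asz local lemma \cite[Chapter 5]{AS}: if finitely many events each have probability at most $p$, each is independent of the collection of all but $q$ of the others, and $ep(q+1)\leq1$, then with positive probability none of them occurs.

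\begin{lemma}\label{lem limit}
For large $d$ there are smooth surfaces $X_d\subset\PP^3$ of degree $d$ with the following property. For any $d_i\to\infty$ and any $g_i\in U(4)$ with $\kappa_{g_i}(0)\in X_{d_i}$, a subsequence of $\kappa_{g_i}^{-1}(X_{d_i})$ converges smoothly near $0$ to a smooth analytic surface that contains no line through $0$.
\end{lemma}

\begin{proof}
Let $\{p_a\}$ be a maximal $d^{-1/2}$-separated subset of $\PP^3$. A ball of radius $r/\sqrt d$ contains at most $C(1+r)^6$ of these points. Choose $g_a\in U(4)$ with $\kappa_{g_a}(0)=p_a$. For a homogeneous polynomial $f$ of degree $d$, write $f^a(z)=f(g_a(1,z/\sqrt d))$.

For a multi-index $m$ with $|m|\leq5$, let $f_{a,m}$ be the polynomial with $(f_{a,m})^a=z^m$. On a unit vector at Fubini--Study distance $r$ from $p_a$,
\[
|f_{a,m}|\leq(\sqrt d\sin r)^{|m|}(\cos r)^{d-5}\leq Ce^{-dr^2/4}.
\]
Let $f=\sum\xi_{a,m}f_{a,m}$, where the $\xi_{a,m}$ are independent and uniform in the unit disc. Fix a large $T$, and let $f_a$ be the partial sum over the points within distance $T/\sqrt d$ of $p_a$. Summing the Gaussian bounds, we find
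\begin{equation}\label{tail}
|f^a(z)|+|f_a^a(z)|\leq Ce^{|z|^2/2}\ \text{ on }\C^3,\qquad|f^a-f_a^a|\leq Ce^{-T^2/32}\ \text{ on }\{|z|\leq3\}.
\end{equation}
Here and below $C$ is independent of $d$, $a$ and $T$.

For a holomorphic function $\varphi$, let $\lambda(\varphi)$ be the smaller of the two numbers
\[
\min_{|z|\leq2,\,|w|=1}\ \max_{0\leq j\leq5}|\partial_w^j\varphi(z)|,\qquad\min_{|z|\leq2}\ \max\big(|\varphi(z)|,|d\varphi(z)|\big).
\]
Put $\eta=e^{-T}$, and let $B_a$ be the event $\lambda(f_a^a)\leq2\eta$. Condition on all coefficients other than the $\xi_{a,m}$ with this $a$. Then $f_a^a$ is a fixed function plus $\sum\xi_{a,m}z^m$. For fixed $(z,w)$, the six numbers $\partial_w^jf_a^a(z)$ have a joint density on $\C^6$ bounded by $C$. The same holds on $\C^4$ for the value and the differential at $z$.

By (\ref{tail}) and the Cauchy estimates, these quantities are uniformly Lipschitz in $(z,w)$. The pairs $(z,w)$ have an $\eta$-net with $C\eta^{-11}$ points, and the points $z$ have one with $C\eta^{-6}$ points. Hence
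\[
\operatorname{Prob}(B_a)\leq C\eta^{-11}\eta^{12}+C\eta^{-6}\eta^{8}\leq Ce^{-T}.
\]
The event $B_a$ is independent of the collection of events whose centers are farther than $2T/\sqrt d$ from $p_a$, and there are at most $CT^6$ others. So for $T$ large the local lemma gives a choice of coefficients for which no $B_a$ occurs. For $T$ large, (\ref{tail}) then gives $\lambda(f^a)\geq\eta$ for all $a$. Fix such a $T$, independent of $d$, and let $X_d=\{f=0\}$.

Every point of $\PP^3$ is $\kappa_{g_a}(z_0)$ for some $a$ and some $|z_0|\leq2$, so $X_d$ is smooth. Along a subsequence of the given sequence, the corresponding points $z_0$ converge, and the functions $f^a$ converge to an entire function $\varphi$ with $\lambda(\varphi)\geq\eta$. At the limit point, $\{\varphi=0\}$ is smooth and contains no line. By (\ref{charts}), a further subsequence of $\kappa_{g_i}^{-1}(X_{d_i})$ converges to the image of this surface under a translation and a unitary map.
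\end{proof}

\begin{proof}[Proof of Theorem \ref{thm hermitian}]
Let $\mathcal S$ be the set of all limit germs in Lemma \ref{lem limit}. It is $U(3)$-invariant, and it is compact by a diagonal argument. Let $H$ and $c$ be given by Proposition \ref{prop germs}.

For $p\in X_d$, choose $g$ with $\kappa_g(0)=p$, and transport the form $H(j^k\kappa_g^{-1}(X_d))$ to $T_pX_d$ by $\kappa_g$. Two choices of $g$ give charts that differ by an element of $U(3)$. By equivariance we obtain a smooth Hermitian form $h_d$ on $T_{X_d}$. Let $\omega_d$ be $h_d$ plus $d$ times the Fubini--Study metric.

If $\kappa_{g_i}^{-1}(X_{d_i})$ converges to $S\in\mathcal S$, then by (\ref{charts}) the forms $\kappa_{g_i}^*\omega_{d_i}$ converge to $|\cdot|^2+h^S$ in $C^2$ near $0$. It follows that for large $d$, the form $\omega_d$ is positive and has holomorphic sectional curvature at most $-c/2$ at every point. Otherwise we could center the charts at points where this fails and pass to a limit, contradicting Proposition \ref{prop germs}. Negativity of the holomorphic sectional curvature persists under small deformations of $X_d$, and the first statement is proved.

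For the second statement, let $X\subset\C^3/\Gamma$ be a smooth surface without entire curves. Its preimage in $\C^3$ contains no line. Let $\mathcal S$ consist of the germs of this preimage, translated to $0$ and rotated by $U(3)$. This set is compact. The metric given by Proposition \ref{prop germs} is invariant under $\Gamma$, so it descends to $X$.
\end{proof}

\begin{thebibliography}{HHMX26}

\bibitem[AS]{AS} N. Alon and J. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.

\bibitem[Bro17]{Bro17} D. Brotbek, \emph{On the hyperbolicity of general hypersurfaces}, Publ. Math. IH\'ES \textbf{126} (2017), 1--34.

\bibitem[BD18]{BD18} D. Brotbek and L. Darondeau, \emph{Complete intersection varieties with ample cotangent bundles}, Invent. Math. \textbf{212} (2018), 913--940.

\bibitem[Dem97]{Dem97} J.-P. Demailly, \emph{Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. \textbf{62}, Part 2, Amer. Math. Soc., 1997, 285--360.

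\bibitem[Den20]{Den20} Y. Deng, \emph{On the Diverio--Trapani conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{53} (2020), 787--814.

\bibitem[Div08]{Div08} S. Diverio, \emph{Differential equations on complex projective hypersurfaces of low dimension}, Compos. Math. \textbf{144} (2008), 920--932.

\bibitem[Don96]{Don96} S. K. Donaldson, \emph{Symplectic submanifolds and almost-complex geometry}, J. Differential Geom. \textbf{44} (1996), 666--705.

\bibitem[GR65]{GR65} H. Grauert and H. Reckziegel, \emph{Hermitesche Metriken und normale Familien holomorpher Abbildungen}, Math. Z. \textbf{89} (1965), 108--125.

\bibitem[HHMX26]{HHMX26} L. Hou, D. T. Huynh, J. Merker and S.-Y. Xie, \emph{Vanishing of invariant 2-jet differentials and improved hyperbolicity degree bounds in dimension two}, arXiv:2603.14881.

\bibitem[Kob70]{Kob70} S. Kobayashi, \emph{Hyperbolic manifolds and holomorphic mappings}, Marcel Dekker, 1970.

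\bibitem[Kob75]{Kob75} S. Kobayashi, \emph{Negative vector bundles and complex Finsler structures}, Nagoya Math. J. \textbf{57} (1975), 153--166.

\bibitem[Moh22]{Moh22} J.-P. Mohsen, \emph{Construction of negatively curved complete intersections}, Duke Math. J. \textbf{171} (2022), 1843--1878.

\bibitem[Sak79]{Sak79} F. Sakai, \emph{Symmetric powers of the cotangent bundle and classification of algebraic varieties}, Lecture Notes in Math. \textbf{732}, Springer, 1979, 545--563.

\bibitem[Siu15]{Siu15} Y.-T. Siu, \emph{Hyperbolicity of generic high-degree hypersurfaces in complex projective space}, Invent. Math. \textbf{202} (2015), 1069--1166.

\bibitem[Sul76]{Sul76} D. Sullivan, \emph{Cycles for the dynamical study of foliated manifolds and complex manifolds}, Invent. Math. \textbf{36} (1976), 225--255.

\bibitem[Wu21]{Wu21} K.-R. Wu, \emph{Positively curved Finsler metrics on vector bundles}, arXiv preprint, July 2021.

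\bibitem[Xie18]{Xie18} S.-Y. Xie, \emph{On the ampleness of the cotangent bundles of complete intersections}, Invent. Math. \textbf{212} (2018), 941--996.

\bibitem[XZ26]{XZ26} S.-Y. Xie and S. Zhao, \emph{Kobayashi hyperbolicity of general surfaces via the Poincar\'e problem}, arXiv:2609.06644.

\end{thebibliography}

\end{document}
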